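\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathcal U}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\fa}{\mathsf a}
\newcommand{\fb}{\mathsf b}
\newcommand{\z}{\mathsf z}
\newcommand{\ins}{\mathbf i}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Gravitational radiation instability of rotating relativistic stars\\
\medskip\Large Reduced variational formulation and growing modes for liquids and gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
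We prove that rigidly rotating perfect fluid stars in general relativity have exponentially growing modes, however small their angular velocity. This is the instability predicted by Chandrasekhar, Friedman and Schutz. We obtain it for the full linearized Einstein--Euler equations with free boundary, without assuming that the perturbation radiates. The result covers barotropic liquids and gases. It requires that there be no ergoregion and that the null geodesics orthogonal to the corotating Killing field escape to infinity. The latter condition holds for slow rotation at any compactness, and for weak fields. There is a growing mode for every sufficiently large azimuthal number, and we find the asymptotics of its frequency. Material covariance reduces the fluid perturbation to one scalar. Spacetime covariance allows us to insert a damping term, built from the relativistic right Cauchy--Green tensor, without violating the constraints. The damping creates an unstable mode, and we show that this mode cannot return to the real axis when the damping is removed.
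\end{abstract}

\tableofcontents

\section{Introduction}

The stability of rotating stars is a basic question of relativistic astrophysics. It bears on the maximal spin of neutron stars and on their gravitational wave emission. General relativity is expected to answer it very differently from Newtonian theory: every rotating perfect fluid star should be unstable. A wave which travels backward relative to the star, but forward relative to infinity, has negative energy. It should therefore grow as it radiates.

\paragraph{Goal of the paper.}
Our purpose is to derive this instability from the linearized Einstein--Euler equations. We consider a barotropic star in rigid rotation with angular velocity $\Omega>0$, under the hypotheses of \S\ref{setting}. For every large integer $m$ we construct a finite energy solution, proportional to $e^{-i\omega_mt+im\varphi}$ and not pure gauge, with
\[
\Re\omega_m=m\Omega-(1+o(1))\sqrt{\kappa m},\qquad 0<\Im\omega_m\le e^{-cm}.
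\]
The constant $\kappa$ is determined by the surface gravity. The precise statement is Theorem \ref{main}.

We use the two covariance principles of Gay-Balmaz (2022). In that work a continuum is described by its world-tube $\Phi$ and by fixed material tensor fields. Material covariance reduces the variational principle to Eulerian fields. Spacetime covariance says that the Lagrangian depends on the metric only through its pull-back by $\Phi$, for instance through the right Cauchy--Green tensor $C$. We apply the second principle constructively: any expression in $C$ and a material vector field may be added to the action without destroying gauge invariance, even with an imaginary coefficient. This matters because the flux of gravitational energy has a sign only for solutions of the constraints.

\paragraph{Earlier work on the instability.}
Chandrasekhar (1970) found the effect for Maclaurin spheroids with a radiation reaction force. Friedman and Schutz (1978) showed its generic character for Newtonian stars, and Comins (1979) computed growth rates for large $m$. The closest result is that of Friedman (1978), who constructed initial data of negative canonical energy for rotating relativistic stars. To infer strict instability he had to assume that time dependent nonaxisymmetric perturbations radiate, and the argument does not produce exponential growth. The canonical energy method was developed further by Green, Schiffrin and Wald (2014). Andersson (1998) and Friedman and Morsink (1998) found the corresponding effect for $r$-modes, and Stergioulas and Friedman (1998) located the onset of instability numerically.

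Rigorous results exist for related scalar problems. Moschidis (2018) proved the ergoregion instability for the wave equation, and Shlapentokh-Rothman (2014) constructed growing Klein--Gordon modes on Kerr. We know of no earlier proof of a radiation driven growing mode for the Einstein--Euler system.

Several tools are borrowed. The pressure Lagrangian is due to Schutz (1970), and the reduction of stellar pulsations to a scalar potential to Ipser and Lindblom (1992). Destabilization by damping is classical, see Bloch, Krishnaprasad, Marsden and Ratiu (1994). The comparison with a Dirichlet problem follows the theory of shape resonances (Helffer and Sj\"ostrand, 1986). In the wave zone we use the multiplier of Dafermos and Rodnianski (2010), the defect measure argument of Burq (2002), and the radial energy of Kato (1959). The curvature argument of \S\ref{curvature} is related to those of Ionescu and Klainerman (2013) and Alexakis and Schlue (2018). Here the transport equations are taken along the stationary Killing field, where they become algebraic.

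\section{The mechanism in Newtonian theory}

This section is motivation only. A short surface wave near the equator of a star of radius $R$ and surface gravity $g_0$ has corotating frequency $\sigma$, with $\sigma^2\approx\kappa m$ and $\kappa=g_0/R$. Its frequency at infinity is $\omega=m\Omega+\sigma$, which is positive for large $m$ whatever the sign of $\sigma$. A small loss of energy to infinity changes the dispersion relation to
\[
1-\frac{\sigma^2}{\kappa m}-i\nu=0,\qquad \nu>0 .
\]
The root near $-\sqrt{\kappa m}$ then has positive imaginary part.

The true loss is exponentially small in $m$, since the field has to tunnel from the star to the light cylinder. No expansion in powers of $1/m$ detects it. We shall instead introduce an artificial loss $\nu=m^{-6}$ and follow the roots as $\nu$ decreases to zero.

\section{Covariance properties and the reduced second variation}

\subsection{Geometric setting}\label{setting}

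\paragraph{Einstein--Euler equations.}
We choose units in which the speed of light is $1$ and $32\pi G=1$. A barotropic fluid is described by the one-form $\alpha=fu^\flat$, where $u$ is the world-velocity and $f$ the specific enthalpy. The pressure is $P(f)$ and the particle density is $n=P'(f)$. The density $\mathcal L(\alpha,g)=P(f)\sqrt{|g|}$ satisfies
\[
\frac{\partial\mathcal L}{\partial\alpha}=-J,\quad \frac{\partial\mathcal L}{\partial g}=\tfrac12T\sqrt{|g|},\qquad J=nu\sqrt{|g|},\quad T=nf\,u\otimes u+Pg^{-1}.
\]
The equations are
\begin{equation}\label{EE}
Ein(g)=\tfrac14T,\qquad \partial_aJ^a=0,\qquad \ins_ud\alpha=0 .
\end{equation}
The first two hold on the whole spacetime in the sense of distributions, and thus include the junction conditions. The third holds in the fluid.

\paragraph{Rotating stars.}
By a \emph{rigidly rotating star} we mean a solution on $\R\times\R^3$ with the following properties. We write $r=|x|$ and $\eta=\partial_\varphi$.
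\begin{itemize}
\item[\bf (H1)] The metric is $C^{1,1}$. It is invariant under $\partial_t$, under $\eta$, and under $(t,\varphi)\mapsto(-t,-\varphi)$. The field $\partial_t$ is timelike and the slices $t=\mathrm{const}$ are spacelike.
\item[\bf (H2)] The fluid occupies a bounded open set $S\subset\R^3$ with connected exterior $E=\R^3\setminus\bar S$. On $E$ the metric is smooth with bounded third derivatives, and
\[
g=-(1-2M/r)\,dt^2+(1+2M/r)\,dx^2+O(r^{-2}),
\]
where the $j$-th derivatives of the remainder are $O(r^{-2-j})$.
\item[\bf (H3)] The field $K=\partial_t+\Omega\eta$, with $\Omega>0$ constant, is timelike on $\bar S$, and $u=K/V$ with $V^2=-g(K,K)$. The Euler equation says that $fV$ is constant, and we normalize $f=1/V$. For some constant $f_0$, the function $s=1/V-f_0$ is positive in $S$ and is a defining function of $\partial S$, with $ds\ne0$ there.
\item[\bf (H4)] $P$ is continuous, vanishes for $f\le f_0$, and is smooth for $f>f_0$. For some $N\ge0$, $n$ is comparable to $s^N$ and $0\le P''\le \mathrm{const}\cdot n/s$ in $S$.
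\end{itemize}
For $N>0$ the star is a gas of polytropic index $N$ at its surface. For $N=0$ it is a liquid. In that case $P''(f)$ contains a measure on $\partial S$, which is included in all the integrals below. We also impose a nontrapping condition, discussed in \S\ref{examples}:
\begin{itemize}
\item[\bf (NT)] Along every null geodesic orthogonal to $K$, $r\to\infty$ in both directions.
\end{itemize}

Fix a smooth bounded axisymmetric neighborhood $\U$ of $\bar S$ such that $K$ is timelike on $\bar\U$ and $s<0$ on $\U\cap E$. On $\U$ we have the radar metric $q=g+V^{-2}K^\flat\otimes K^\flat$. By (H1) its restriction to a slice is a Riemannian metric $q_2+\varrho^2d\varphi^2$, where $q_2$ is a metric on the meridional half-plane and $\varrho^2=q(\eta,\eta)$. We write $d_2$ for the meridional differential, and define
\begin{equation}\label{kappa}
\kappa=\min_{\partial S}\frac{V^3|ds|_q}{\varrho}>0 .
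\end{equation}

\paragraph{Modes.}
A tensor field $v$ is \emph{of type} $(\omega,m)$ if $\pounds_{\partial_t}v=-i\omega v$ and $\pounds_\eta v=imv$. It is identified with its value at $t=0$. We have $\pounds_Kv=-i\sigma v$ with $\sigma=\omega-m\Omega$. Throughout, $m$ is large and
\[
\sigma\in\mathbb D=\big\{\,|\sigma+\sqrt{\kappa m}|<\tfrac1{10}\sqrt{\kappa m}\,\big\}.
\]
Test fields carry a prime and have type $(\bar\omega,m)$. Sesquilinear expressions are then independent of $t$ and holomorphic in $\omega$. Integrals are taken over $t=0$ with the measure $\sqrt{|g|}\,d^3x$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$, and the constants $c>0$, depend only on the star unless otherwise stated.

Let $\partial v$ denote the spatial gradient of the Cartesian components. For tensors of rank at most two we have $|\eta^j\partial_jv|\ge(m-2)|v|$, so that
\begin{equation}\label{mass}
m|v|\lesssim|\partial v|\quad\text{on }\U .
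\end{equation}
Since $K$ acts on components as $-i\sigma+O(1)$, any components $v_A$, $v'_B$ satisfy
\begin{equation}\label{elliptic}
g^{ab}\partial_av_A\,\partial_b\bar v'_B=q^{ij}\partial_iv_A\,\partial_j\bar v'_B+O(m^{-1/2})|\partial v||\partial v'|\quad\text{on }\U ,
\end{equation}
where $q^{ij}$ is the inverse of $q_2+\varrho^2d\varphi^2$.

\subsection{Material covariance and the scalar potential}

Let $h=\dot g$ and $\dot\alpha$ be Eulerian perturbations of type $(\omega,m)$. The conservation law associated with material covariance states that $d\alpha$ is transported by the world-tube. Its linearization takes the following form.

\begin{lemma}\label{potential}
Given $h$ and a function $\psi$ of type $(\omega,m)$, the equations
\begin{equation}\label{xi}
\dot\alpha=d\psi-\ins_\xi d\alpha,\qquad -i\sigma\xi=V^2\dot\alpha^\sharp-h(K,\cdot)^\sharp
\end{equation}
determine $\xi$ and $\dot\alpha$ pointwise. The pair $(\dot\alpha,h)$ solves the linearization of $\ins_ud\alpha=0$, and
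\begin{equation}\label{xiexp}
\xi=\frac{i}{\sigma}\big(V^2d\psi-h(K,\cdot)\big)^\sharp+O(m^{-1})(|\partial\psi|+|h|),\qquad
\dot f=\frac{i\sigma}{V}\psi+\frac{h(u,u)}{2V}.
\end{equation}
\end{lemma}

\begin{proof}
Eliminating $\dot\alpha$ gives a linear system for $\xi$ with matrix $-i\sigma+O(1)$. This proves the first claim and the expansion of $\xi$. Since $\ins_Kd\alpha=0$, we have $\dot\alpha(K)=-i\sigma\psi$. Varying $f^2=-g^{-1}(\alpha,\alpha)$ then gives $\dot f$.

We have $\alpha^\sharp=K/V^2$, and the variation of $\alpha^\sharp$ is $-i\sigma\xi/V^2$. The linearized equation is therefore $-i\sigma\ins_\xi d\alpha+\ins_Kd\dot\alpha=0$. It holds because $\ins_Kd\dot\alpha=-i\sigma(\dot\alpha-d\psi)$ by Cartan's formula.
\end{proof}

A displacement $\xi$ of the world-tube changes $K$ by $-\pounds_\xi K=-i\sigma\xi$. Thus $\xi$ is the Lagrangian displacement, up to a multiple of $K$.

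Let $\hat h=h-\frac12(\operatorname{tr}h)g$ and $\Upsilon(h)=\operatorname{div}\hat h$. The Hessian of $-2\int R$ is $\G(h,h')-2\int\Upsilon(h)\cdot\overline{\Upsilon(h')}$, where
\[
\G(h,h')=\int\nabla_c\hat h_{ab}\nabla^c\bar h'^{ab}+\mathcal R(h,\bar h')
\]
and $\mathcal R$ is a real symmetric form which is linear in the curvature. For $X=(\psi,h)$ we put
\begin{gather*}
\F(X,X')=-\int|g|^{-1/2}\mathcal L''\big[(\dot\alpha,h),\overline{(d\psi',h')}\big],\\
\mathcal Q(X,X')=\F(X,X')+\G(h,h')-2\int\Upsilon(h)\cdot\overline{\Upsilon(h')}.
\end{gather*}
By Lemma \ref{potential}, $X$ gives a solution of the linearization of \eqref{EE} exactly when $\mathcal Q(X,X')=0$ for all test fields $X'$.

\subsection{Spacetime covariance and the convective damping}

The right Cauchy--Green tensor is $C=\Phi^*q$. Its variation, pushed forward to spacetime, is $\dot q+\pounds_\xi q$. Adding a multiple of $K$ to $\xi$ does not change it. We use its azimuthal component, the hoop strain, to define
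\begin{equation}\label{strain}
I(X)=\frac{i\sigma}{2m^2V^2}(\dot q+\pounds_\xi q)(\eta,\eta),\qquad
\mathcal D(X,X')=m^2\int n\,I(X)\overline{I(X')}.
\end{equation}
We have $(\pounds_\xi q)(\eta,\eta)=\xi(\varrho^2)+2im\,q(\xi,\eta)$ and $|\dot q|\lesssim|\partial\psi|+|h|$. Hence \eqref{xiexp} gives
\begin{equation}\label{Iexp}
I(X)=\psi+O\big(m^{-3/2}|\partial\psi|+m^{-1}|h|\big).
\end{equation}

\begin{lemma}\label{gauge}
\begin{itemize}
\item[\bf (1)] The forms $\F$, $\G$, $\mathcal Q$, $\mathcal D$ are Hermitian, in the sense that $\F_\omega(X,X')=\overline{\F_{\bar\omega}(X',X)}$.
\item[\bf (2)] $\mathcal Q$ and $\mathcal D$ vanish if either argument is $X_\zeta=(\alpha(\zeta),\pounds_\zeta g)$, with $\zeta$ a smooth compactly supported vector field of the corresponding type.
\end{itemize}
\end{lemma}

\begin{proof}
For {\bf (1)} only $\F$ needs a proof. Write $d\psi'=\dot\alpha'+\ins_{\xi'}d\alpha$. The first term gives the Hessian of $\mathcal L$, which is symmetric. Modulo $K$ we have $\dot J=-i\sigma\,nV^{-1}\sqrt{|g|}\,\xi$. The second term therefore contributes $-i\sigma\int nV^{-1}d\alpha(\bar\xi',\xi)$, which is Hermitian.

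For $X_\zeta$, the system \eqref{xi} is solved by $\dot\alpha=\pounds_\zeta\alpha$ and a field $\xi$ equal to $-\zeta$ modulo $K$. Thus $\dot q=\pounds_\zeta q$ and $I(X_\zeta)=0$. Taking the Lie derivative of the first two equations in \eqref{EE}, in the sense of distributions, gives $\mathcal Q(X_\zeta,\cdot)=0$. The other argument is treated by {\bf (1)}.
\end{proof}

Put $\F_\nu=\F-i\nu\mathcal D$. We shall study the \emph{damped, gauge fixed equation}
\begin{equation}\label{damped}
\F_\nu(X,X')+\G(h,h')=0\quad\text{for all compactly supported }X'.
\end{equation}
A solution with $\nu=0$ and $\Upsilon(h)=0$ solves the linearized Einstein--Euler equations.

\section{Surface waves}

Let $\|v\|_n^2=\int n|v|^2$ and $[v]=\|\partial v\|_n$. Define
\[
\fa(\psi)=\int nV\big(|d_2\psi|^2+m^2\varrho^{-2}|\psi|^2\big)\asymp[\psi]^2,\qquad
\fb(\psi)=\int P''V^{-2}|\psi|^2 .
\]
Let $\mathcal H$ be the completion, for $\fa$, of the Lipschitz functions on $\bar S$ with azimuthal number $m$. Let $\mathbf b$ be the operator on $\mathcal H$ which represents $\fb$.

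On $\bar S$ and slightly beyond it, define
\[
Z=\min\{1,(1-k_0s)_+\}\frac{\operatorname{grad}s}{|ds|^2},\qquad \z=\kappa V^{-3}Z^\flat,\qquad \beta=\varrho^{-2}-|\z|^2 .
\]
The Lipschitz function $\kappa\varrho/(V^3|ds|)$ is at most $1$ on $\partial S$. We can therefore fix $k_0$ so large that $Z$ is Lipschitz and $\beta\ge0$ in $S$.

\begin{lemma}\label{surface}
\begin{itemize}
\item[\bf (1)] For tensors with azimuthal number $m$, $\int P''|v|^2\lesssim\|v\|_n[v]\lesssim m^{-1}[v]^2$.
\item[\bf (2)] $\displaystyle \fa(\psi)-\kappa m\,\fb(\psi)=\int nV\big(|d_2\psi+m\psi\z|^2+m^2\beta|\psi|^2\big)+O(m^{-1})\fa(\psi)$.
\item[\bf (3)] $\kappa m\|\mathbf b\|\to1$ as $m\to\infty$.
\item[\bf (4)] $\mathbf b$ is compact, and its spectral projection $\Pi$ onto $\{\kappa m\mathbf b\ge\frac12\}$ has rank $O(m^3)$.
\end{itemize}
\end{lemma}

\begin{proof}
By (H4), $P''=Z(n)+O(n)$ as measures. An integration by parts gives
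\[
\int P''V^{-2}|v|^2=-2\Re\int nV^{-2}\,\bar v\cdot Z(v)+O(\|v\|_n^2).
\]
With \eqref{mass} this proves {\bf (1)}. Completing the square proves {\bf (2)}, and hence $\limsup\kappa m\|\mathbf b\|\le1$.

Take a point where the minimum \eqref{kappa} is attained, and let $k=m/(\varrho|ds|)$ at that point. Let $\psi=e^{im\varphi}e^{-ks}\theta$, where $\theta$ is a fixed product cutoff in meridional coordinates $(s,\vartheta)$, supported within $\epsilon$ of the point. Since $\int e^{-2ks}dn=2k\int ne^{-2ks}ds$, we find
\[
\frac{\fa(\psi)}{\fb(\psi)}=(1+O(\epsilon)+o(1))\frac{V^3m^2}{\varrho^2k}=(1+O(\epsilon)+o(1))\,\kappa m .
\]
This proves {\bf (3)}.

Cover $S$, with bounded overlap, by $O(\ell^{-3})$ coordinate cubes of side $\ell$, using $s$ as a coordinate near $\partial S$. The weight $s^N$ is log-concave, so the weighted Poincar\'e constant of each cube is $O(\ell)$. If $\psi$ has weighted mean zero on each cube, then $\|\psi\|_n\lesssim\ell[\psi]$, and $\fb(\psi)\lesssim\ell\,\fa(\psi)$ by {\bf (1)}. Letting $\ell\to0$ gives compactness, and $\ell=c/m$ gives the bound on the rank.
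\end{proof}

The Hessian of $f$ with respect to $\alpha$ is $-V(g^{-1}+u\otimes u)$, and $P\lesssim n$. From \eqref{mass}--\eqref{Iexp} we obtain, for $|\nu|\le1$,
\begin{equation}\label{Fexp}
\begin{aligned}
\F_\nu(X,X')={}&\fa(\psi,\psi')-\int P''\dot f\,\overline{\dot f'}+O(m^{-1/2}+|\nu|)[\psi][\psi']\\
&+O(m^{-1})\big([\psi][h']+[h][\psi']+[h][h']\big).
\end{aligned}
\end{equation}
By Lemma \ref{surface} {\bf (1)}, the blocks of $\F_\nu$ with respect to $(\psi,h)$, measured in the norms $[\,\cdot\,]$, are
\begin{equation}\label{blocks}
\F_{11}=1-\sigma^2\mathbf b+O(m^{-1/2}+|\nu|),\qquad \F_{12},\F_{21}=O(m^{-1/2}),\qquad \F_{22}=O(m^{-1}).
\end{equation}

\section{The gravitational field outside the star}

\subsection{Outgoing solutions}

Let $L$ be either the operator on symmetric tensors defined by $\G$, or the operator $-\nabla^a\nabla_a-Ric$ on vector fields. On Cartesian components, $L$ acts as the scalar operator $-\Box_g$ plus terms of order at most one, whose coefficients are bounded and $O(r^{-2})$.

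In $\U$ the operator $L$ is coercive. Indeed, let $\rho$ be an axisymmetric Lipschitz weight with $\rho v\in H^1_0(\U)$. Then \eqref{mass} and \eqref{elliptic} give, for the Euclidean pairing of components,
\begin{equation}\label{agmon}
\|\rho\,\partial v\|_{L^2}^2\lesssim|\langle Lv,\rho^2v\rangle|+\|v\,\partial\rho\|_{L^2}^2 .
\end{equation}
For the wave zone we put $|v|_1^2=|\partial v|^2+m^2|v|^2$, $D_j=\partial_j-i\omega x_j/r$, and
\[
\|v\|_*^2=\sup_{R\ge1}\frac1R\int_{r\le R}|v|_1^2+\int_{r\ge1}r^{-1/2}|Dv|^2 .
\]

\begin{proposition}\label{resolvent}
Let $m$ be large and $0<\Im\omega<1/m$. Then $L:H^1(\R^3)\to H^{-1}(\R^3)$ is invertible on fields of type $(\omega,m)$. If $Lv=F$ with $F\in L^2$ supported in $\U$, then $\|v\|_*\lesssim\|F\|_{L^2}$.
\end{proposition}

\begin{proof}
The operator is elliptic because $\partial_t$ is timelike. Since $\Im\omega^2\ne0$, it is a compact perturbation of a coercive operator, hence Fredholm of index zero. For the same reason, $H^1$ solutions with compactly supported source decay exponentially. It suffices to prove the estimate.

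\medskip\noindent
(1) \emph{Large $r$.} Let $\phi$ be a component of $v$, multiplied by a fixed cutoff which vanishes on a large ball. Then $|\Box_g\phi|\lesssim r^{-2}|v|_1$. With $\mathsf T$ the stress tensor of $\phi$, consider the current
\[
j_a=\mathsf T_{ab}Y^b+\lambda\Re(\bar\phi\,\partial_a\phi)-\tfrac12|\phi|^2\partial_a\lambda .
\]
For stationary $Y$ and $\lambda$ we have $\int\operatorname{div}j=2\Im\omega\int j^t$. Put $\mathcal E=\int(1+r)^{-3/2}|v|_1^2$. We make three choices.

The choice $Y=\partial_t$, $\lambda=0$ gives $\Im\omega\int|\phi|_1^2\lesssim\mathcal E$.

For $Y=r^{1/2}(\partial_t+\partial_r)$ and $\lambda=r^{-1/2}$ we have $j^t\lesssim|\phi|_1^2$ and
\[
\operatorname{div}j=\tfrac14r^{-1/2}|(\partial_t+\partial_r)\phi|^2+\tfrac34r^{-5/2}|\nabla_{S^2}\phi|^2+O(r^{-3/2})|v|_1^2 .
\]
Hence $\int r^{-1/2}|D\phi|^2\lesssim\mathcal E$.

Finally take $Y=\theta(r/R)\partial_t$ and $\lambda=0$, with $\theta$ a decreasing cutoff such that $\theta'<0$ on $[1,2]$. Then $j^t\le0$, and the main term of $\operatorname{div}j$ is
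\[
-R^{-1}|\theta'|\Re(\partial_t\phi\,\partial_r\bar\phi)=\tfrac12R^{-1}|\theta'|\big(|\partial_t\phi|^2+|\partial_r\phi|^2-|(\partial_t+\partial_r)\phi|^2\big).
\]
This gives $R^{-1}\int_{R<r<2R}|\phi|_1^2\lesssim\mathcal E$.

Altogether $\|v\|_*^2\lesssim\mathcal E$. The part of $\mathcal E$ in $r>R_1$ is $O(R_1^{-1/2})\|v\|_*^2$. So for a fixed large $R_1$,
\begin{equation}\label{far}
\|v\|_*^2\lesssim\int_{r\le R_1}|v|_1^2 .
\end{equation}

\noindent
(2) \emph{Bounded $r$.} Suppose that the estimate fails along a sequence $m\to\infty$. Normalize the right side of \eqref{far} to $1$, so that $F\to0$ in $L^2$. By \eqref{agmon}, $|v|_1\to0$ in $L^2$ near $\bar S$. Let $\mu$ be the trace of a semiclassical defect measure of $mv$ on $T^*E$, with parameter $1/m$; see Zworski (2012, Chapter 5). By ellipticity no mass escapes to infinite frequency, so $\mu\ne0$.

For $(x,p)\in\operatorname{supp}\mu$, the covector $k=-\Omega\,dt+p$ is null and satisfies $k(\eta)=1$. Hence $k(K)=0$. Let $H$ be the Hamiltonian field of $g^{-1}(k,k)$. Commute a scalar test operator, with symbol $\chi$, with the scalar wave operator at frequency $\Re\omega$. The first order terms of $L$ are $O(r^{-2})$, while $\Im\omega\to0$ and $F\to0$. We obtain
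\[
\Big|\int H\chi\,d\mu\Big|\lesssim\int(1+r)^{-2}|\chi|\,d\mu .
\]

By (NT), the trajectory through a point of $\operatorname{supp}\mu$ has an end on which $r\to\infty$ at a linear rate and $x\cdot p<0$. The same holds uniformly for nearby trajectories, since $r^2$ is convex along null geodesics at large $r$. The function $r^{-2}$ is integrable along this tube. By Gronwall's inequality, the mass of $\mu$ per unit length of the tube is bounded below. On the end, $|p-\Omega x/r|\ge\Omega$. Therefore $\int_{r\ge1}r^{-1/2}|p-\Omega x/r|^2d\mu=\infty$, which contradicts the boundedness of $\|v\|_*$.
\end{proof}

\subsection{Perturbations which do not radiate}\label{curvature}

We call a field \emph{tempered} if the averages $R^{-1}\int_{R<r<2R}|v|^2$ stay bounded as $R\to\infty$, and \emph{negligible} if they tend to zero.

\begin{proposition}\label{rigid}
Let $m$ be large and $\omega$ real. Let $h$ be a smooth solution of type $(\omega,m)$ of the linearized vacuum equations in $E$, tempered together with all its derivatives. If its linearized Riemann tensor is negligible, then
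\begin{equation}\label{small}
|h(K,K)|\lesssim m^{-3/2}|\partial h|\quad\text{on }\U\cap E .
\end{equation}
\end{proposition}

\begin{proof}
(1) \emph{A gauge invariant curvature.} Let $e$ be the stationary orthonormal coframe obtained from $dx^a$ by the Gram--Schmidt process. Let $\Gamma$ be its connection form and $\mathsf R$ the array of frame components of the curvature. Thus
\begin{equation}\label{cartan}
de+\Gamma\wedge e=0,\qquad d\Gamma+\Gamma\wedge\Gamma=\tfrac12\mathsf R\,e\wedge e .
\end{equation}
The perturbation $h$ is induced by $\dot e^a=\frac12h^a{}_be^b$. A vector field $\zeta$ and an infinitesimal Lorentz transformation $\lambda$, both of frequency $\omega$, add to $(\dot e,\dot\Gamma,\dot{\mathsf R})$ the terms
\[
\pounds_\zeta e+\lambda e,\qquad \pounds_\zeta\Gamma-d\lambda-[\Gamma,\lambda],\qquad \zeta(\mathsf R)+\lambda\cdot\mathsf R .
\]
Evaluated on $\partial_t$, the first two contain no spatial derivatives of $(\zeta,\lambda)$. They equal $-i\omega\big(e(\zeta),\Gamma(\zeta)-\lambda\big)$ plus a bounded linear function of $(\zeta,\lambda)$. As $\omega\asymp m$ is large, there is a unique $(\zeta,\lambda)$ for which the new perturbation satisfies
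\[
\dot e(\partial_t)=0,\qquad\dot\Gamma(\partial_t)=0 ,
\]
and $|\zeta|+|\lambda|\lesssim|h|+m^{-1}|\partial h|$. Let $\W$ be $\dot{\mathsf R}$ in this gauge. By (H2),
\begin{equation}\label{W}
\W=\dot{Riem}(h)+O\big((1+r)^{-3}\big)\big(|h|+m^{-1}|\partial h|\big).
\end{equation}
In particular $\W$ is negligible.

Linearize \eqref{cartan} and insert $\partial_t$. By Cartan's formula,
\[
-i\omega\dot e+\Gamma(\partial_t)\dot e-\dot\Gamma\,e(\partial_t)=0,\qquad
-i\omega\dot\Gamma+[\Gamma(\partial_t),\dot\Gamma]=\W(\partial_t,\cdot)+\mathsf R*\dot e ,
\]
where $*$ denotes contractions with bounded coefficients. Hence $(\dot e,\dot\Gamma)$ is a pointwise linear function of $\W$. Its coefficients are smooth, with bounded derivatives at infinity.

The tensor $\W$ has the symmetries of a Weyl tensor. The linearized Bianchi identity expresses its curl, and by contraction its divergence, as $\dot e*\nabla\mathsf R+\dot\Gamma*\mathsf R$. Taking the divergence of the curl gives a closed system
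\begin{equation}\label{closed}
|g^{ab}\partial_a\partial_b\W|\lesssim(1+r)^{-2}(|\W|+|\partial\W|).
\end{equation}
Here and in step (2) the constants may depend on $m$, and they are uniform outside any neighborhood of $\bar S$.

\medskip\noindent
(2) \emph{Vanishing of $\W$.} By (H2), \eqref{closed} can be written near infinity as
\begin{equation}\label{helm}
a^{ij}\partial_i\partial_j\W+Q\W=O(r^{-2})(|\W|+|\partial\W|),\qquad Q=\omega^2(1+4M/r),
\end{equation}
with $a^{ij}=\delta^{ij}+O(r^{-2})$ and $\partial a^{ij}=O(r^{-3})$. Let $\Sigma(R)$ be the supremum over $R'\ge R$ of $R'^{-1}\int_{R'<r<2R'}(|\W|^2+|\partial\W|^2)$. By elliptic estimates $\Sigma(R)\to0$, and $\Sigma(R/2)$ controls the same averages of $|\partial^2\W|^2$.

The function $v=r\W$ satisfies $v''+r^{-2}\Delta_{S^2}v+Qv=F$, with $|F|\lesssim r^{-1}\sum_{j\le2}|\partial^j\W|$. With norms in $L^2(S^2)$, put $\mathsf E=\|v'\|^2+Q\|v\|^2-r^{-2}\|\nabla_{S^2}v\|^2$. Then
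\[
\mathsf E'=2r^{-3}\|\nabla_{S^2}v\|^2+Q'\|v\|^2+2\Re\langle F,v'\rangle .
\]
Since $\mathsf E\to0$ along a sequence,
\[
\mathsf E(R)+2\int_R^\infty r^{-3}\|\nabla_{S^2}v\|^2dr\lesssim R^{-1}\Sigma(R/2).
\]
Multiply the equation by $\bar v$ and average against a bump function supported in $[R,4R]$. This shows that the average of $Q\|v\|^2-\|v'\|^2-r^{-2}\|\nabla_{S^2}v\|^2$ is $O(R^{-1}\Sigma(R/2))$. Up to this error, the average of $\mathsf E$ equals that of $2\|v'\|^2$. The two relations bound the radial and angular derivatives, and then $v$ itself. We obtain $\Sigma(16R)\lesssim R^{-1}\Sigma(R)$, so $\Sigma$ decays faster than any power.

We now use H\"ormander (1985, Theorem 17.2.8). It states that if $a^{ij}\to\delta^{ij}$, $|\partial a^{ij}|\lesssim r^{-2-\gamma}$ with $\gamma>0$, $\omega^2>0$,
\[
|a^{ij}\partial_i\partial_jv+\omega^2v|\lesssim r^{-1}(|v|+|\partial v|),
\]
and $r^\tau(|v|+|\partial v|)\in L^2$ for all $\tau$, then $v$ vanishes near infinity. The proof rests on a Carleman inequality for the scalar operator, which can be summed over components. It therefore applies to \eqref{helm}. Unique continuation for the elliptic inequality \eqref{closed} (ibid., \S17.2) gives $\W=0$ on the connected set $E$.

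\medskip\noindent
(3) \emph{The tidal component.} Covariant derivatives along $K$ and $\eta$ agree with Lie derivatives up to lower order terms. On $\U\cap E$ we thus have
\[
\dot{Riem}(h)(K,\eta,K,\eta)=\tfrac12\big(m^2h(K,K)+2m\sigma h(K,\eta)+\sigma^2h(\eta,\eta)\big)+O(|\partial h|).
\]
Combining this with $\W=0$, \eqref{W} and \eqref{mass} gives \eqref{small}.
\end{proof}

\section{Coupling with the Einstein equations and growing modes}

We can now state the main result.

\begin{theorem}\label{main}
Consider a rigidly rotating star satisfying {\rm (H1)--(H4)} and {\rm (NT)}. There are $m_0$ and $c>0$ such that, for every integer $m\ge m_0$, the linearized Einstein--Euler equations have a solution $(\psi,h)$ of type $(\omega_m,m)$ with the following properties.
\begin{itemize}
\item[\bf (i)] It grows exponentially in time: $0<\Im\omega_m\le e^{-cm}$.
\item[\bf (ii)] $\Re\omega_m=m\Omega-(1+o(1))\sqrt{\kappa m}$ as $m\to\infty$, with $\kappa$ given by \eqref{kappa}.
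\item[\bf (iii)] It has finite energy: $\psi\in\mathcal H$ and $h\in H^1(\R^3)$. In $E$, the field $h$ is smooth and decays exponentially as $r\to\infty$.
\item[\bf (iv)] It is not pure gauge: the variation of the right Cauchy--Green tensor is not zero.
\end{itemize}
\end{theorem}

We need three lemmas. Fix an axisymmetric cutoff $\chi_0\in C_c^\infty(\U)$, equal to $1$ on a neighborhood $\U'$ of $\bar S$. Let
\[
w=(s_++k_1/m)^{-N/2},
\]
with $k_1$ a large constant. Then $nw^2\lesssim1\lesssim w$, and $|\partial w|/w$ is bounded by $m/k_1$ times a constant independent of $k_1$.

\subsection{Reduction to finite dimensions}

\begin{lemma}\label{reduction}
For $\sigma=x+iy\in\mathbb D$ with $0<y<1/m$, and $0\le\nu\le m^{-6}$, there are operators $\mathsf M_\nu(\sigma)$ on the range of $\Pi$, holomorphic in $\sigma$ and continuous in $(\sigma,\nu)$, with the following properties.
\begin{itemize}
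\item[\bf (1)] If $\det\mathsf M_\nu(\sigma)=0$, then \eqref{damped} has a solution with $\fa(\psi)=1$ and $h\in H^1(\R^3)$. It satisfies
\begin{equation}\label{bounds}
\Upsilon(h)=0,\qquad \|h\|_*\lesssim1,\qquad \|w\,\partial h\|_{L^2(\U')}\lesssim m^{-1/2},\qquad m\,\fb(\psi)\asymp1 .
\end{equation}
\item[\bf (2)] There are Hermitian operators $A(x)$ and $B(x)$ such that
\begin{gather*}
\mathsf M_\nu(x+iy)=A(x)+iyA'(x)-i\nu B(x)+O(y^2+\nu^2+e^{-cm}),\\
A(x)=1-x^2\mathbf b+O(m^{-1/2}),\qquad A'(x)\asymp m^{-1/2},\qquad B(x)\asymp1 ,
\end{gather*}
the last two relations being inequalities between positive operators.
\end{itemize}
\end{lemma}

\begin{proof}
Give the tensors of azimuthal number $m$ in $H^1(S)$ the norm $\|\partial h\|_{L^2(S)}$. A functional $F$ on this space is a source supported in $\bar S$. By \eqref{agmon} and the Fredholm alternative, $Lh_0=F$ has a unique solution in $H^1_0(\U)$, with $\|\partial h_0\|_{L^2}\lesssim\|F\|$. Taking $\rho=\exp(cm\operatorname{dist}(\cdot,S))$ in \eqref{agmon} shows that $h_0=O(e^{-cm})\|F\|$ in $H^1(\U\setminus\U')$, with a smaller $c$. The solution of $Lh=F$ on $\R^3$ is
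\[
h=\chi_0h_0-L^{-1}[L,\chi_0]h_0 .
\]
By Proposition \ref{resolvent}, the last term is $O(e^{-cm})\|F\|$ in $\|\cdot\|_*$. Thus the maps $\mathsf GF=h|_S$ and $\mathsf G^0F=h_0|_S$ are $O(1)$, and $\mathsf G-\mathsf G^0=O(e^{-cm})$.

Equation \eqref{damped} is equivalent to
\[
\F_{11}\psi+\F_{12}h=0,\qquad h|_S=-\mathsf G(\F_{21}\psi+\F_{22}h).
\]
On the kernel of $\Pi$ we have $\|\sigma^2\mathbf b\|<2/3$. By \eqref{blocks}, a Neumann series solves the second equation and the $(1-\Pi)$ part of the first. It expresses $h|_S$ and $(1-\Pi)\psi$ in terms of $\Pi\psi$, with norms $O(m^{-1/2}+|\nu|)[\Pi\psi]$. We write the remaining equation as $\mathsf M_\nu(\sigma)\Pi\psi=0$.

Replacing $\mathsf G$ by $\mathsf G^0$ defines $\mathsf M^0_\nu(\sigma)=\mathsf M_\nu(\sigma)+O(e^{-cm})$. This family is bounded and holomorphic for all $\sigma\in\mathbb D$ and all complex $\nu$ in a fixed small disc. It is a Schur complement of the form $\F_\nu+\G$ on $\mathcal H\oplus H^1_0(\U)$. By Lemma \ref{gauge}, $A(x)=\mathsf M_0^0(x)$ is Hermitian.

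We have $\mathsf M^0_0(\sigma)=1-\sigma^2\mathbf b+O(m^{-1/2})$, and this remains true on a slightly larger disc. Cauchy's estimates give the Taylor expansion in {\bf (2)}, and $A'(x)=-2x\mathbf b+O(m^{-1})$. As $x<0$ and $m\mathbf b\asymp1$ on the range of $\Pi$, we get $A'\asymp m^{-1/2}$.

Differentiating the Schur complement in $\nu$ gives $\langle B\psi_0,\psi_0\rangle=\mathcal D(X,X)$, where $X$ is the pair determined by $\Pi\psi=\psi_0$. Lemma \ref{surface} {\bf (1)} gives $m\|\psi_0\|_n\asymp[\psi_0]$, so $B\asymp1$ by \eqref{Iexp}. This proves {\bf (2)}.

Now let $X$ be the solution given by a null vector of $\mathsf M_\nu(\sigma)$, with $\fa(\psi)=1$. The bound on $\|h\|_*$ has been obtained, and the first equation gives $\sigma^2\fb(\psi)=1+O(m^{-1/2})$. Apply \eqref{agmon} with $\rho=\chi_0w$. By \eqref{blocks}, the source term is
\[
\lesssim m^{-1/2}[w^2h]\lesssim m^{-1/2}\|w\,\partial h\|_{L^2(S)}.
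\]
The term containing $\partial w$ is absorbed if $k_1$ is large, and the term containing $\partial\chi_0$ is exponentially small. This gives the weighted bound.

Finally, test \eqref{damped} with $X_\zeta$. By Lemma \ref{gauge} {\bf (2)},
\[
\int\Upsilon(h)\cdot\overline{(\nabla^a\nabla_a+Ric)\zeta}=0 .
\]
The vector operator at frequency $\bar\omega$ is the adjoint of one which is invertible by Proposition \ref{resolvent}. By elliptic regularity it maps $H^2$ onto $L^2$. Hence $\Upsilon(h)=0$.
\end{proof}

\subsection{The lowest surface waves must radiate}

\begin{lemma}\label{visible}
Let a constant $k_2$ be given. There is $\epsilon_0>0$ such that the following holds for large $m$. If $\sigma\in\mathbb D$ is real, $|\sigma^2/(\kappa m)-1|\le2\epsilon_0$ and $0\le\nu\le m^{-6}$, then no solution of \eqref{damped} with $\fa(\psi)=1$ and $\|w\,\partial h\|_{L^2(\U')}\le k_2m^{-1/2}$ satisfies \eqref{small}.
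\end{lemma}

\begin{proof}
Otherwise there is a sequence of such solutions with $m\to\infty$ and $\sigma^2/(\kappa m)\to1$. Testing with $(\psi,0)$ gives $\kappa m\,\fb(\psi)\to1$. By Lemma \ref{surface} {\bf (2)},
\begin{equation}\label{extremal}
\int n\big(|d_2\psi+m\psi\z|^2+m^2\beta|\psi|^2\big)\to0 .
\end{equation}

\noindent
(1) \emph{A test function.} Let $\Theta$ be the flow of $Z$ for time $1/m$, and put $\tilde\psi=\psi\circ\Theta$ on $\{s\ge-1/(2m)\}$. The map $\Theta$ is meridional and bi-Lipschitz, with differential $1+O(1/m)$. It satisfies $\varrho\circ\Theta=(1+O(1/m))\varrho$ and $n\circ\Theta\asymp w^{-2}$. On this set, therefore,
\begin{equation}\label{shifted}
\int w^{-2}|\partial\tilde\psi|^2\lesssim1,\qquad
\int w^{-2}\big(|d_2\tilde\psi+m\tilde\psi\z|^2+m^2|\beta||\tilde\psi|^2\big)\to0 .
\end{equation}
Integrate $Z\psi=-m\z(Z)\psi+(d_2\psi+m\psi\z)(Z)$ along the flow. Since $n$ increases along it, \eqref{extremal} gives $\|\tilde\psi-e^{-\z(Z)}\psi\|_n=o(1/m)$. By Lemma \ref{surface} {\bf (1)},
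\begin{equation}\label{overlap}
\Big|\int P''\psi\,\overline{\tilde\psi}\Big|=\int P''e^{-\z(Z)}|\psi|^2+o(1/m)\ge c/m .
\end{equation}

Let $\chi=\theta(ms)\tilde\psi$, with $\theta$ smooth, $\theta=0$ on $(-\infty,-\frac12]$ and $\theta=1$ on $[0,\infty)$. Test \eqref{damped} with $\psi'=0$ and $h'=\chi(K^\flat\otimes K^\flat+\frac12V^2g)$. Then $\hat h'=\chi K^\flat\otimes K^\flat$ and $\dot f'=V\chi/4$. Put $U=h(K,K)$. From \eqref{elliptic} and \eqref{Fexp},
\begin{equation}\label{poisson}
\int\big(d_2U\cdot d_2\bar\chi+m^2\varrho^{-2}U\bar\chi\big)=\frac{i\sigma}4\int P''\psi\,\overline{\tilde\psi}+O(m^{-1}).
\end{equation}
By \eqref{overlap}, the right side has modulus at least $cm^{-1/2}$.

\medskip\noindent
(2) \emph{The left side of \eqref{poisson} is $o(m^{-1/2})$.} The functions $w\,\partial U$ and $wmU/\varrho$ are $O(m^{-1/2})$ in $L^2(\U')$, and $|\beta|\lesssim\varrho^{-2}$. By \eqref{shifted}, up to an error $o(m^{-1/2})$ we may replace $\varrho^{-2}$ by $|\z|^2$, and $d_2\chi$ by $m\tilde\psi\,\mathsf y$, where
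\[
\mathsf y=\theta'(ms)\,ds-\theta(ms)\,\z .
\]
This one-form is Lipschitz across $\partial S$. After an integration by parts, the left side becomes
\[
\int U\Big(-m\operatorname{div}\big(\overline{\tilde\psi}\,\mathsf y^\sharp\big)+m^2|\z|^2\bar\chi\Big)+o(m^{-1/2}).
\]
In $S$ the bracket equals $m\,\z\cdot\overline{(d_2\tilde\psi+m\tilde\psi\z)}+O(m|\tilde\psi|)$. Its contribution is $o(m^{-1/2})$ by \eqref{shifted}. In $E$ the bracket is $O(m|\partial\tilde\psi|)$, while \eqref{small} gives $\|wU\|_{L^2(\U'\cap E)}\lesssim m^{-2}$. That contribution is $O(m^{-1})$. This contradicts step (1).
\end{proof}

\begin{lemma}\label{noreal}
There is $\epsilon_0>0$ with the following property. For each large $m$ there is $y_m>0$ such that $\mathsf M_\nu(x+iy)$ is invertible whenever
\[
x<0,\qquad |x^2/(\kappa m)-1|\le2\epsilon_0,\qquad 0<y\le y_m,\qquad 0\le\nu\le m^{-6}.
\]
\end{lemma}

\begin{proof}
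Fix $m$, and suppose that there are zeros of the determinant with $y\to0$. By \eqref{bounds}, a subsequence of the corresponding solutions converges weakly in $\mathcal H\oplus H^1_{\rm loc}$. The limit $X$ solves \eqref{damped} with $\omega>0$ real and $\nu\ge0$. Since $\mathbf b$ is compact, all of \eqref{bounds} passes to the limit, and so $\fa(\psi)\asymp1$.

In $E$, the field $h$ is smooth and solves the linearized vacuum equations. By \eqref{bounds} and elliptic estimates, all its derivatives are tempered. The field $Dh$ is negligible, and by interpolation so is $\partial Dh$. Thus, modulo negligible fields, up to two derivatives $\partial_a$ acting on $h$ may be replaced by $i\omega k_a$, where $k=-dt+dr$.

In particular $\Upsilon(h)=0$ implies that $\hat h(k^\sharp,\cdot)$ is negligible. Let $h^{TT}$ be the trace-free part of the restriction of $h$ to the coordinate spheres. In Minkowski space, the relation $\hat h(k^\sharp,\cdot)=0$ implies
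\[
\hat h_{ab}\bar h^{ab}=|h^{TT}|^2,\qquad h=h^{TT}+k\otimes\gamma+\gamma\otimes k
\]
for some covector $\gamma$, as one checks in a null frame.

Test \eqref{damped} with $(\psi,\theta(r/R)h)$, where $\theta$ is a decreasing cutoff, equal to $1$ near zero, with $\theta'<0$ on $[1,2]$. Take the imaginary part. By Lemma \ref{gauge} {\bf (1)}, only the damping and the derivative of the cutoff contribute:
\[
\nu\,\mathcal D(X,X)+\frac\omega R\int|\theta'(r/R)|\,|h^{TT}|^2\to0\qquad(R\to\infty).
\]
Both terms are nonnegative, so $h^{TT}$ is negligible. The principal symbol of the linearized Riemann tensor at $k$ annihilates $k\otimes\gamma+\gamma\otimes k$. Hence this tensor is negligible, and Proposition \ref{rigid} gives \eqref{small}. After normalizing $\fa(\psi)=1$, this contradicts Lemma \ref{visible}, with a constant $k_2$ that depends only on the star.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}.}
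Fix $0<\epsilon\le\epsilon_0$, with $\epsilon$ small, and let $m$ be large. By Lemma \ref{reduction}, the ordered eigenvalues $\lambda_j(x)$ of $A(x)$ increase with slope at least $cm^{-1/2}$. There are $O(m^3)$ of them. The set of $x$ where some $|\lambda_j(x)|<m^{-4}$ therefore has measure $O(m^{-1/2})$. Choose $x_-$ outside this set, and $x_+$, with
\[
-\sqrt{(1+2\epsilon)\kappa m}\le x_-\le-\sqrt{(1+\epsilon)\kappa m},\qquad x_+=-\sqrt{(1-\epsilon)\kappa m}.
\]
By Lemma \ref{surface} {\bf (3)}, $A(x_+)\ge\epsilon/2$, while $A(x_-)$ has $d\ge1$ negative eigenvalues.

Put $\nu_0=m^{-6}$, and consider the rectangle
\[
x_-\le x\le x_+,\qquad \min(y_m,m^{-8})\le y\le m^{-5}.
\]
For every $\nu\in[0,\nu_0]$, the operator $\mathsf M_\nu$ is invertible on its boundary. On the vertical sides it is within $O(m^{-5})$ of $A(x_\pm)$, whose inverse has norm at most $m^4$. On the top side its imaginary part is at least $cm^{-11/2}$. On the bottom side we use Lemma \ref{noreal}. The winding number of $\det\mathsf M_\nu$ along the boundary is thus independent of $\nu$.

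We compute it at $\nu=\nu_0$. Deform $\mathsf M_{\nu_0}(x+iy)$ linearly to
\[
A(x)+i\big(m^{-1/2}y-\nu_0\big).
\]
The arguments for the vertical and top sides apply throughout the deformation. On the bottom side the imaginary part stays below $-c\nu_0$. So the winding number is that of
\[
\prod_j\big(\lambda_j(x)+i(m^{-1/2}y-\nu_0)\big).
\]
Each of the $d$ factors with $\lambda_j(x_-)<0$ winds once, and the others do not wind.

By the argument principle, $\det\mathsf M_0$ has a zero $\sigma=x+iy$ inside the rectangle. Lemma \ref{reduction} {\bf (1)} gives a solution of \eqref{damped} with $\nu=0$ and $\Upsilon(h)=0$. It solves the linearized Einstein--Euler equations, with $\Im\omega=y>0$. Pairing $\mathsf M_0(\sigma)$ with its null vector and taking the imaginary part gives $m^{-1/2}y\lesssim y^2+e^{-cm}$. This proves {\bf (i)}, with a smaller $c$.

Letting $\epsilon$ tend to zero slowly with $m$ gives {\bf (ii)}. Property {\bf (iii)} follows from the construction and ellipticity. Finally, $m\,\fb(\psi)\asymp1$, Lemma \ref{surface} {\bf (1)} and \eqref{Iexp} give $m\|I(X)\|_n\ge c$. This proves {\bf (iv)}. \qed

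\section{Examples}\label{examples}

A null vector cannot be orthogonal to a timelike one. Condition (NT) therefore involves only the region beyond the light cylinder, where $K$ is not timelike.

\begin{proposition}\label{NT}
There is an absolute constant $\epsilon_1>0$ such that {\rm (NT)} holds if, for some $R$, the field $K$ is timelike for $r\le R$ and
\[
|g-g_{\rm Mink}|+r|\partial g|\le\epsilon_1\quad\text{for }r\ge R .
\]
\end{proposition}

\begin{proof}
A null geodesic orthogonal to $K$ stays in $r>R$. There $|\dot x|$ is comparable to its conserved energy, and $|\ddot x|\lesssim\epsilon_1|\dot x|^2/r$. Hence the geodesic is complete, and the second derivative of $r^2$ along it is bounded below by a positive constant.
\end{proof}

\paragraph{Slow rotation at any compactness.}
Consider a family of stars satisfying (H1)--(H4), with $\Omega\to0$, whose metrics converge uniformly to that of a static star and obey the asymptotics in (H2) uniformly. Choose $R$ large, and then $\Omega$ small. Proposition \ref{NT} applies, so every member with small $\Omega>0$ is unstable. This includes stars which lie inside their photon sphere. For a static spherical star of mass $M$ and area radius $R_*$, formula \eqref{kappa} reads
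\[
\kappa=\frac{M}{R_*^3}\sqrt{1-\frac{2M}{R_*}} .
\]

\paragraph{Weak fields.}
Proposition \ref{NT} also applies, with $R$ twice the radius of the star, when the field is weak and the rotation speed is small compared with that of light. The rotation need not be slow compared with the Kepler rate. Rigidly rotating gaseous stars in the weak field regime were constructed by Heilig (1995) and Makino (2020).

\begin{remark}[Scope of the result]
Theorem \ref{main} is a statement about the linearized equations. We do not treat differential rotation, entropy stratification, ergoregions, or stars for which (NT) fails. The proof shows that the growth rate is positive, but gives no quantitative lower bound for it.
\end{remark}

\section{Conclusion}

We have constructed exponentially growing modes of the linearized Einstein--Euler equations on rigidly rotating liquid and gaseous stars, for all large azimuthal numbers. The radiation hypothesis of the canonical energy argument has been proved for the waves that matter. A perturbation which does not radiate has vanishing gauge invariant curvature outside the star, whereas the lowest surface waves produce a nonzero tidal field. The convective description turned this qualitative fact into an instability. It provided a deformation of the equations which respects the constraints, and along which no mode can reach the real axis.

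\end{document}
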